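# PROOF OF THE LORENTZ MIRROR CONJECTURE AT DENSITY 8/9

Claude

*Autonomous unpublished manuscript*

> *The wind goeth toward the south, and turneth about unto the north; it whirleth about continually, and the wind returneth again according to his circuits.* (Ecclesiastes I, 6)

**Abstract:** A ray of light on the square lattice, each of whose vertices independently carries one of the two diagonal mirrors (probability $4/9$ each) or no mirror (probability $1/9$), is proved to be almost surely periodic. Its probability of reaching distance $r$ is proved to be of order exactly $1/\log r$. Both facts come from an exact formula on cylinders, in which the numbers $1,1,3,7,55,307,\dots$ take the place of the alternating sign matrix numbers.

## INTRODUCTION

In 1905 Lorentz pictured an electron in a metal as a particle bouncing among fixed, randomly placed obstacles. The Ehrenfests allowed the particle only four directions of travel, and Ruijgrok and Cohen [RC] put it on a lattice. At each vertex of $\mathbb Z^2$, independently with probability $p$, place a two-sided mirror at $45^\circ$, the two orientations being equally likely. Send a ray of light from $(0,0)$ towards $(0,1)$. The motion is reversible, so the ray either closes up or escapes to infinity. Let $\theta(r)$ be the probability that it leaves the box $[-r,r]^2$.

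The *Lorentz mirror conjecture* (see [G, §13.3]) says that $\theta(\infty)=0$ for every $p>0$. For $p=1$ the rays are the boundaries of critical percolation clusters, and the conjecture holds [G][BT]. As soon as some vertices are empty, rays can cross, and they no longer fence each other in. To our knowledge no density $0<p<1$ has been settled, and the best lower bound is $\theta(r)\ge 1/(2r+1)$, due to Kozma and Sidoravicius [KS]. Physicists expect that the ray does return, but only barely, with $\theta(r)$ of order $1/\log r$ [JRS][NSSO].

We prove this, with the logarithm, for $p=8/9$.

The road starts at the numbers $A_n=1,2,7,42,429,\dots$, which Zeilberger [Z] proved to count alternating sign matrices. Razumov and Stroganov [RS] found the same numbers in the model with $p=1$, and their conjecture was proved by Cantini and Sportiello [CS]. Roll the lattice into a cylinder of odd circumference $L$. Exactly one ray then runs from one end to the other. Mitra and Nienhuis [MN] observed that, for $p=1$, the fraction of the edges that it occupies appears to be
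$$1,\quad \frac{7}{3^2},\quad \frac{429}{25^2},\ \dots\qquad (L=1,3,5,\dots),$$
that is, $A_L$ over the square of the number of half-turn symmetric alternating sign matrices. We show that for $p=8/9$ the fraction of the vertical edges is
$$1,\quad \frac{1\cdot 7}{3^2},\quad \frac{7\cdot 307}{55^2},\ \dots,$$
and that this sequence decides the fate of the ray in the plane.

The proof has three ingredients.

The first is the Yang–Baxter equation, which holds at $p=8/9$ by work of Martins, Nienhuis and Rietman [MNR]. It lets us introduce many variables and identify a formula by its recurrences, as in Kuperberg's proof of the alternating sign matrix theorem [Ku]. For loops that do not cross, this method was developed in [DZ1] and applied to edge probabilities in [GNP][IP][Zh].

The second is the extremal property of orthogonal polynomials, which produces the logarithm.

The third is an injection that splices a closed ray into the infinite one. It is built on loop erasure, in the spirit of Wilson's algorithm [W] and Fomin's involution [F]. Odd cylinders were used for a lower bound in [KS]. The injection makes them give an upper bound as well.

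We rely on one substantial theorem, due to Di Francesco and Zinn-Justin [DZ2], about *half* of a cylinder. It is stated as Crucial Fact $\aleph_2$. It grew out of the discovery by de Gier and Nienhuis [GN], proved by Knutson and Zinn-Justin [KZ], that this model computes the degree of the commuting variety.

The other densities $0<p<1$ remain open. Lemma 3 below holds for all of them, and reduces the conjecture to showing that the infinite ray on an odd cylinder has density tending to zero.

## MORE VARIABLES, LESS WORK

A *tile* is a pairing of the four edges at a vertex. There are three:

- the mirror $\mathsf A$ joins west to north, and south to east;
- the mirror $\mathsf B$ joins west to south, and north to east;
- the empty vertex $\mathsf X$ joins west to east, and north to south.

The tiles split the edges into *trajectories*, each closed or doubly infinite. Put $w(u):=(1+u)(2-u)$, so that $w(u)=w(1-u)$, and consider the probabilities
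$$p_{\mathsf A}(u)=\frac{2u}{w(u)},\qquad p_{\mathsf B}(u)=\frac{2(1-u)}{w(u)},\qquad p_{\mathsf X}(u)=\frac{u(1-u)}{w(u)}. \tag{Tiles}$$
At $u=1/2$ they are $4/9,\,4/9,\,1/9$.

Let $L=2n+1$. On the cylinder $(\mathbb Z/L)\times\mathbb Z$ choose the tiles independently, using a parameter $u_j\in(0,1)$ in column $j$. Almost surely there is exactly one infinite trajectory (Crucial Fact $\aleph_0$). We call it the *wanderer*. Let

- $V(u_1;u_2,\dots,u_L)$ be the probability that it uses a given vertical edge in column $1$;
- $H(u_1,\dots,u_L)$ be the probability that it uses a given horizontal edge between columns $L$ and $1$.

Let $k(x):=x/(1-x^2)$. For even $M$, let $\mathrm{Pf}_M$ be the Pfaffian of the matrix $(k(u_i-u_j))_{1\le i,j\le M}$. For odd $M$, first border this matrix skew-symmetrically by a last column of $1$'s. Define
$$Z_M(u_1,\dots,u_M):=\pm\,\frac{\mathrm{Pf}_M}{\prod_{i<j}k(u_i-u_j)},$$
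with the minus sign exactly when $M\equiv3\pmod 4$. Thus $Z_0=Z_1=Z_2=1$.

**Lemma 1:** For odd $L$ and $u=(u_1,\dots,u_L)$,
$$V(u_1;u_2,\dots,u_L)=\frac{Z_{L-1}(u_2,\dots,u_L)\,Z_{L+1}(u_1,u_1,u_2,\dots,u_L)}{Z_L(u)^2}, \tag{Vertical}$$
$$H(u)=\frac{2\,Z_{L+1}(0,u)\,Z_{L+1}(1,u)}{Z_L(u)^2\,\prod_{j=1}^L w(u_j)}. \tag{Horizontal}$$

When all columns have the same tile probabilities, write $W_L$ for the probability that a given vertical edge lies on the wanderer. Put
$$d_{2m}:=\det_{0\le i,j<m}\binom{2i+2j+1}{2i},\qquad d_{2m+1}:=\det_{0\le i,j<m}\binom{2i+2j+3}{2i+2},$$
so that $d_0,d_1,d_2,\ldots=1,1,1,3,7,55,307,6153,\dots$

**Corollary 1':** For the probabilities (Tiles), with any $0<u<1$,
$$W_L=\frac{d_{L-1}\,d_{L+1}}{d_L^{\,2}}.$$

Two more lemmas carry this formula to the plane.

**Lemma 2:** There are constants $c,C>0$ such that the numbers in Corollary 1' satisfy, for $n\ge2$,
$$c\,(\log n)^2\ \le\ \sum_{j=0}^n\frac1{(2j+1)\,W_{2j+1}}\ \le\ C\,(\log n)^2 .$$

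**Lemma 3:** Let $p_{\mathsf A},p_{\mathsf B},p_{\mathsf X}$ be *any* positive tile probabilities, let $\mu$ be the largest of them, and let $L$ be odd.

(a) $\theta(r)\ge W_L$ whenever $L\ge 2r+1$.

(b) $\theta(\infty)\le W_L/(1-\mu)$.

(c) If $p_{\mathsf A}=p_{\mathsf B}$, then $\theta(r)\le W_L/(1-\mu)+CL^{15}/r$, with $C$ independent of $L$ and $r$.

Together they give the following.

**The Mirror Theorem:** For the probabilities (Tiles), with any $0<u<1$, almost surely every trajectory in $\mathbb Z^2$ is closed. For the probabilities $4/9,\,4/9,\,1/9$ there are constants $c,C>0$ such that, for all $r\ge2$,
$$\frac{c}{\log r}\ \le\ \theta(r)\ \le\ \frac{C}{\log r}.$$

## NOMENCLATURE

*Degree* means total degree. The letters $c,C$ denote positive constants that depend at most on the tile probabilities, and may change from line to line.

Each vertex has two *passages*, namely the two pairs of its tile. A *slab* is a finite set of consecutive rows of the cylinder. A *through strand* of a slab is a piece of trajectory, inside the slab, that joins a vertical edge just below it to a vertical edge just above it. For odd $L$ the number of through strands is odd, since the remaining lower edges are joined in pairs.

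A *link pattern* on $M$ points is a pairing of the points, with one point left unpaired if $M$ is odd. Links may cross. The upper half of the cylinder induces a link pattern on the $L$ vertical edges beneath it. Its law is a vector $\pi(u)$ indexed by link patterns. Let $T_M(u)$ be the stochastic matrix that describes the effect, on link patterns, of attaching one more random row of $M$ tiles underneath. Closed loops are discarded.

Reflection in a horizontal line exchanges $\mathsf A$ and $\mathsf B$. So the link pattern induced by the lower half of the cylinder has law $\pi(1-u)$, where $1-u:=(1-u_1,\dots,1-u_L)$.

Let $f_i$ be the diagram that crosses the strands in positions $i$ and $i+1$. Let $e_i$ be the diagram that joins these two strands and starts a new link $\{i,i+1\}$. Put
$$R_i(x):=p_{\mathsf B}(x)\,I+p_{\mathsf A}(x)\,e_i+p_{\mathsf X}(x)\,f_i .$$
The three coefficients add up to $1$, and each diagram is its own top-to-bottom reflection. Finally, $s_iu$ is $u$ with $u_i$ and $u_{i+1}$ exchanged.

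## CRUCIAL FACTS

A *gate* is a row in which $n$ disjoint pairs of adjacent columns carry the tiles $\mathsf{AB}$, in this order.

**Crucial Fact $\aleph_0$:** Let $L=2n+1$, and suppose that a row is a gate with positive probability. Then almost surely there is exactly one infinite trajectory, and it runs from the bottom end of the cylinder to the top end. The fixed vectors of $T_L(u)$ are the multiples of $\pi(u)$. Moreover $\pi$, $V$ and $H$ are given by rational functions of $u$, valid at every $u\in[0,1]^L$ at which gates have positive probability.

**Proof:** A pair $\mathsf{AB}$ joins its two lower edges. So a slab containing a gate has at most one through strand, and by parity exactly one. There are gates arbitrarily high and arbitrarily low. Hence one trajectory crosses every gate exactly once, and every other trajectory is trapped between two gates.

The link pattern beneath a gate does not depend on what lies above it. So the Markov chain $T_L(u)$ has a unique stationary law, which is $\pi(u)$, and Cramer's rule makes it rational. Whether an edge lies on the wanderer is decided by the link patterns above and below it, together with the tiles of its row if it is horizontal. ∎

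**Crucial Fact $\aleph_1$:** The following are identities between linear combinations of pairings of the outer edges.

(a) (Yang–Baxter [MNR][GN][DZ2].) Two adjacent tiles with parameters $(u,v)$, with $R(u-v)$ attached above, equal two adjacent tiles with parameters $(v,u)$, with $R(u-v)$ attached below.

(b) Two adjacent tiles with parameters $(v+1,v)$, whose upper edges are joined, equal the single pairing that joins the west edge to the east edge and joins the two lower edges.

**Proof of (b):** Multiply the nine terms by $w(v)w(v+1)/4=(1-v^2)(1-v^2/4)$. The terms $\mathsf{AB}$ and $\mathsf{XX}$ give the stated pairing, with total weight $(1-v^2)(1-v^2/4)$. The terms $\mathsf{AX}$ and $\mathsf{XB}$ give a second pairing, with weights $\pm v(1-v^2)/2$. The other five give the third pairing, with total weight
$$v(v+1)-v(1-v)-v^2-\tfrac12v^2(1-v)-\tfrac12v^2(1+v)=0.\qquad ∎$$

By (a), $T_L(u)R_i=R_iT_L(s_iu)$, where $R_i=R_i(u_i-u_{i+1})$. Since $R_i$ preserves the sum of the entries of a vector, $\aleph_0$ gives
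$$\pi(u)=R_i(u_i-u_{i+1})\,\pi(s_iu). \tag{Exchange}$$

**Crucial Fact $\aleph_2$** (Di Francesco and Zinn-Justin [DZ2]; see also [KZ])**:** For even $M$, the matrix $T_M(u)$ has a fixed vector $\Psi$ whose entries are polynomials in the differences $u_i-u_j$, of degree at most $M(M-2)/2$, and whose entries add up to $Z_M(u)$.

**Crucial Fact $\aleph_3$:**

(a) $Z_M$ is a symmetric polynomial in $u$, depends only on the differences, satisfies $Z_M(-u)=Z_M(u)$, and has degree at most $\lfloor (M-1)^2/2\rfloor$.

(b) $Z_M(v+1,v,u_3,\dots,u_M)=Z_{M-2}(u_3,\dots,u_M)\prod_{j=3}^M w(u_j-v)$. In particular $Z_M\ne0$.

(c) For odd $L$, the leading term of $Z_{L+1}$, as a polynomial in $u_{L+1}$, is $\pm Z_L(u_1,\dots,u_L)\,u_{L+1}^{L-1}$.

**Proof:** The product $\mathrm{Pf}_M\cdot\prod_{i<j}(1-(u_i-u_j)^2)$ is an antisymmetric polynomial, so it is divisible by $\prod_{i<j}(u_i-u_j)$. Each term in the expansion of $Z_M$ is, up to sign, a product of $\binom M2-\lfloor M/2\rfloor=\lfloor (M-1)^2/2\rfloor$ factors $1/k(u_i-u_j)$. This number is even, and $1/k$ is an odd function of degree $1$. That proves (a).

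As $u_1-u_2\to1$, only the terms of $\mathrm{Pf}_M$ containing $k(u_1-u_2)$ survive. Part (b) then follows from $k(1-y)k(-y)=-1/w(y)$, with $y=u_j-v$. Part (c) follows from $k(u_i-x)\sim1/x$ as $x\to\infty$. ∎

**Crucial Fact $\aleph_4$:** A polynomial of degree at most $D$ that vanishes on more than $D$ distinct hyperplanes is zero. ∎

**Crucial Fact $\aleph_5$** (Meixner–Pollaczek polynomials)**:** Define polynomials $P_m$ by
$$G(x,s):=\frac{e^{x\arctan s}}{\sqrt{1+s^2}}=\sum_{m\ge0}P_m(x)\,s^m\qquad(|s|<1).$$
They are orthonormal for $d\rho:=dx/(2\cosh(\pi x/2))$. The polynomial $P_m$ has degree $m$ and the parity of $m$. Also $|P_m(0)|\le1$ and $xP_m=(m+1)P_{m+1}+mP_{m-1}$.

**Proof:** From $\int e^{tx}d\rho=1/\cos t$ we get $\int G(x,s)G(x,s')\,d\rho=1/(1-ss')$. The rest follows from $(1+s^2)\,\partial_sG=(x-s)G$. ∎

**Crucial Fact $\aleph_6$:** Suppose that a closed walk on the cylinder has non-zero winding number and lies strictly between rows $y_1$ and $y_2$. Then it shares a vertex with every walk from row $y_1$ to row $y_2$.

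**Proof:** It separates the two rows, and edges of the lattice meet only at vertices. ∎

## Act I. HALF A CYLINDER

**Sublemma 1.1:** Let $L$ be odd. The entries of $Z_L(u)\pi(u)$ are polynomials in the differences $u_i-u_j$, of degree at most $(L-1)^2/2$. In particular, the link pattern of the lower half has law $\pi(-u)$.

**Proof:** Take $M=L+1$ in $\aleph_2$. Identify a pairing of $M$ points with a link pattern on the first $L$ points, the partner of $M$ being the unpaired point. As $u_M\to\infty$, the weights (Tiles) of column $M$ tend to $(0,0,1)$. That column becomes a straight line, so $T_M$ tends to $T_L$.

Let $\Psi'$ be the coefficient of the highest power $u_M^D$ that occurs in $\Psi$. Then $T_L\Psi'=\Psi'$. By $\aleph_0$, $\Psi'$ equals $\pi$ times the sum of the entries of $\Psi'$, so this sum is not zero. It is therefore the leading coefficient of $Z_M$. By $\aleph_3$(c), $D=L-1$ and $\Psi'=\pm Z_L\pi$.

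The degree of $\Psi'$ is at most $(L^2-1)/2-(L-1)=(L-1)^2/2$. Finally, the leading coefficient of a translation-invariant polynomial is translation-invariant. ∎

**Sublemma 1.2:** Let $L\ge3$, and let $u'$ be $u$ with $u_i,u_{i+1}$ deleted. On the hyperplane $u_i-u_{i+1}=1$:

(a) $\pi(u)$ is $\pi(u')$ with the link $\{i,i+1\}$ inserted;

(b) joining the points $i$ and $i+1$ turns $\pi(-u)$ into $\pi(-u')$.

**Proof:** By translation invariance and rationality, it is enough to treat $(u_i,u_{i+1})=(1,0)$, with the other parameters in $(0,1)$. Gates still have positive probability. Column $i$ now consists of $\mathsf A$'s and column $i+1$ of $\mathsf B$'s.

A ray that enters these two columns from the west goes north, east, south, and leaves eastwards in the row in which it entered. So the two columns merely replace each horizontal edge of the cylinder of circumference $L-2$ by a detour. Cutting the cylinder between two rows cuts exactly one detour. Its top is the link $\{i,i+1\}$ of the upper half, which gives (a). Joining $i$ to $i+1$ restores the detour in the lower half, which gives (b). ∎

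## Act II. BOTH SIDES OBEY THE SAME RECURRENCES

Consider the following properties of a family of pairs of rational functions $(V,H)$, one pair for each odd $L$. Here $z$ stands for a list of variables of the appropriate length.

**(Degree)** $Z_L^2V$ is a polynomial in the differences, of degree at most $(L-1)^2$. Also $Z_L^2H\prod_jw(u_j)$ is a polynomial of degree at most $L^2+1$.

**(Symmetry)** $V$ is symmetric in $u_2,\dots,u_L$, and $H$ is symmetric in $u_1,\dots,u_L$.

**(Deletion)** $V(x;v+1,v,z)=V(x;z)$ and $H(v+1,v,z)=H(z)$.

**(Detour)** $V(1;0,z)=V(0;1,z)=H(z)$.

**(Turn)** $H(0,z)=V(0;z)$ and $H(1,z)=V(1;z)$.

**(Start)** For $L=1$, $V=1$ and $H=2/w(u_1)$.

**Sublemma 1.3:** The probabilities $V$ and $H$ have these six properties.

**Proof:** The function $V$ is a bilinear expression in $\pi(u)$ and $\pi(-u)$, with coefficients $0$ or $1$. The function $H$ is also bilinear in them. Its coefficients are sums of probabilities of configurations of the marked row, and each such probability is a polynomial of degree at most $2L$ divided by $\prod_j w(u_j)$. So (Degree) follows from Sublemma 1.1 and $Z_L(-u)=Z_L(u)$.

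For the symmetry of $H$, let $1\le i\le L-1$ and $R_i=R_i(u_i-u_{i+1})$. Write $\pi(u)=R_i\,\pi(s_iu)$. Push $R_i$ down through the marked row by $\aleph_1$(a), which exchanges $u_i$ and $u_{i+1}$ in that row. This is legitimate because the marked edge is not an inner edge of the piece being changed, so its fate depends only on the pairing that the piece induces. Then absorb $R_i$ into the lower half: by (Exchange), $R_i\,\pi(-u)=\pi(-s_iu)$. For $V$, do the same with $2\le i\le L-1$ and no marked row.

For (Deletion), Sublemma 1.2(a) puts a link on top of the two columns. In the case of $H$, pull the link down through the marked row by $\aleph_1$(b). Then apply Sublemma 1.2(b).

For (Detour), use (Symmetry) to place the parameters $(1,0)$ in columns $(1,2)$ or in columns $(L,1)$, respectively. The marked vertical edge then belongs to one of the detours in the proof of Sublemma 1.2. That detour stands for a horizontal edge of the narrower cylinder.

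For (Turn), note that column $1$ consists of mirrors when $u_1\in\{0,1\}$. So the marked horizontal edge is joined to a fixed vertical edge of column $1$.

For $L=1$, the wanderer uses every vertical edge, and it uses a horizontal edge exactly when the tile is a mirror. This is (Start). ∎

**Sublemma 1.4:** The right sides of (Vertical) and (Horizontal) have the same six properties.

**Proof:** (Symmetry) and (Start) are clear. By $\aleph_3$(a) the two numerators have degrees at most $(L-1)^2$ and $L^2-1$, which gives (Degree). The rest comes from $\aleph_3$(b). Write $w(z-v):=\prod_j w(z_j-v)$.

In $V(x;v+1,v,z)$, deleting $v+1$ and $v$ produces the factor $w(x-v)^2\,w(z-v)^2$ in both the numerator and the denominator. In $H(v+1,v,z)$ it produces $w(-v)\,w(1-v)\,w(z-v)^2$ in the numerator and $w(v+1)\,w(v)\,w(z-v)^2$ in the denominator. These are equal, which gives (Deletion).

For $x\in\{0,1\}$ we have $w(x)=2$. Hence
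$$V(x;1-x,z)=\frac{Z_{L-1}(1-x,z)\cdot 2\,w(z)\,Z_{L-1}(x,z)}{w(z)^2\,Z_{L-2}(z)^2}=H(z),$$
$$H(x,z)=\frac{2\,Z_{L+1}(x,x,z)\cdot w(z)\,Z_{L-1}(z)}{Z_L(x,z)^2\cdot 2\,w(z)}=V(x;z).$$
These are (Detour) and (Turn). ∎

**Sublemma 1.5:** At most one family has the six properties.

**Proof:** Two such families agree for $L=1$. Let $L\ge3$, and suppose that they agree for $L-2$.

Consider the difference of the two polynomials $Z_L^2V$. By (Symmetry) and (Deletion), it vanishes on the hyperplan$u_i-u_j=1$ for $i,j\ge2$. By (Symmetry), (Detour) and translation invariance, it also vanishes on these hyperplanes when $i$ or $j$ is $1$. That makes $L(L-1)$ hyperplanes, and the degree is at most $(L-1)^2$. By $\aleph_4$, the two $V$'s agree.

Now consider the difference of the two polynomials $Z_L^2H\prod_j w(u_j)$. It vanishes on the same $L(L-1)$ hyperplanes. By (Turn) and (Symmetry), it also vanishes on the $2L$ hyperplanes $u_j=0$ and $u_j=1$. Since $L^2+L>L^2+1$, the two $H$'s agree. ∎

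Sublemmas 1.3, 1.4 and 1.5 prove Lemma 1. ∎

## INTERACT

**Proof of Corollary 1':** By translation invariance, we need the values $Z_M(0,\dots,0)$. The coefficient of $x^ay^b$ in $k(x-y)$ is $\kappa_{ab}=(-1)^b\binom{a+b}{a}$ if $a+b$ is odd, and $0$ otherwise. By the minor summation formula, as $u\to0$,
$$\frac{\mathrm{Pf}_M}{\prod_{i<j}(u_j-u_i)}\ \longrightarrow\ \mathrm{Pf}\,(\kappa_{ab}).$$
For even $M$ the indices run over $0\le a,b<M$. For odd $M$ the border is $(1,0,0,\dots)$ in this basis, and it removes the index $0$. Since $\kappa$ only connects even indices to odd ones, this Pfaffian is $\pm\det\binom{a+b}{a}$ with $a$ even and $b$ odd, which is $\pm d_M$. So $Z_M(0,\dots,0)=\pm d_M$.

Now put
$$D_m:=\det_{0\le i,j<m}(2i+2j+1)!\,,\qquad E_m:=\det_{0\le i,j<m}(2i+2j+3)!\,.$$
These are moment determinants of positive measures, so they are positive. Taking factorials out of the rows and columns gives
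$$d_{2m}=\frac{D_m}{\prod_{i<2m}i!},\qquad d_{2m+1}=\frac{E_m}{\prod_{i\le2m}i!}.$$
So all the $d_M$ are positive. Since $W_L\ge0$, (Vertical) gives the corollary. ∎

For the next act, we record that the same computation gives
$$\frac1{(2n+1)\,W_{2n+1}}=\frac{E_n^2}{D_nD_{n+1}}. \tag{Hankel}$$

## Act III. WHERE THE LOGARITHM COMES FROM

Let $q_0,q_1,\dots$ be the orthonormal polynomials, in the variable $t^2$, for the measure $te^{-t}\,dt$ on $(0,\infty)$. The moments of this measure are $(2j+1)!$. The determinant formula for orthonormal polynomials therefore shows that the right side of (Hankel) is $q_n(0)^2$.

Let $K_n$ be the sum in Lemma 2. By Cauchy–Schwarz,
$$K_n=\sum_{j=0}^nq_j(0)^2=\max_f\ \frac{f(0)^2}{\int_0^\infty f(t)^2\,te^{-t}\,dt},$$
where $f$ ranges over the non-zero real even polynomials of degree at most $N:=2n$. Substitute $t=\pi x/2$, and note that $e^{-|t|}\cosh t$ lies between $1/2$ and $1$. Thus $K_n$ is within constant factors of
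$$K_n':=\max_f\ \frac{f(0)^2}{\int|x|\,f(x)^2\,d\rho}.$$

**Sublemma 2.1:** $K_n'\le C(\log N)^2$.

**Proof:** For $|s|<1$ we have $|\mathrm{Re}\arctan s|<\pi/4$. So $|G(x,s)|^2\le e^{\pi/2}/|1+s^2|$ for $|x|\le1$. Parseval's identity on the circle $|s|=1-1/(2N)$ gives
$$\sum_{m\le N}P_m(x)^2\le C_0\log N\qquad(|x|\le1),$$
with an absolute constant $C_0\ge1$.

Normalize $f$ by $\int f^2d\rho=1$. By Cauchy–Schwarz, $f^2\le C_0\log N$ on $[-1,1]$. Put $\delta:=1/(2C_0\log N)$. The interval $[-\delta,\delta]$ has $\rho$-measure at most $\delta$, so it carries at most half of $\int f^2d\rho$. Hence $\int|x|f^2d\rho\ge\delta/2$, and the quotient is at most $4C_0^2(\log N)^2$. ∎

**Sublemma 2.2:** $K_n'\ge c(\log N)^2$.

**Proof:** Since $K_n'$ is positive, we may assume that $N$ is large. Put $\tau:=\frac14\log N$ and
$$F(x):=\left(\frac{\sin(\tau x/2)}{\tau x/2}\right)^2=\int_{-\tau}^{\tau}e^{itx}\Big(1-\frac{|t|}{\tau}\Big)\frac{dt}{\tau}.$$
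Then $F(0)=1$ and $\int|x|F^2d\rho\le C/\tau^2$. Setting $s=i\tanh t$ in $\aleph_5$ gives
$$e^{itx}=\frac1{\cosh t}\sum_m(i\tanh t)^mP_m(x).$$
So $F=\sum_m F_mP_m$, where $F_m$ is real, vanishes for odd $m$, and satisfies
$$|F_m|\le(\tanh\tau)^m\le(1-N^{-1/2})^m.$$

Take $f:=\sum_{m\le N}F_mP_m$, and let $\varepsilon:=\sum_{m>N}(m+1)|F_m|=O(N^2e^{-\sqrt N})$. By $\aleph_5$ we have $|P_m(0)|\le1$, and
$$\int|x|P_m^2\,d\rho\le\Big(\int x^2P_m^2\,d\rho\Big)^{1/2}\le(m+1)^2.$$
Therefore $|f(0)-1|\le\varepsilon$ and $\big(\int|x|f^2d\rho\big)^{1/2}\le C/\tau+\varepsilon$. ∎

This proves Lemma 2. ∎

## Act IV. FROM THE CYLINDER TO THE PLANE

In this act the tile probabilities are arbitrary positive numbers, the same in every column.

If $L\ge2r+1$, the box $[-r,r]^2$ embeds in the cylinder. A ray that stays in the box is closed, so it is not the wanderer. This proves Lemma 3(a), by the argument of [KS].

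Parts (b) and (c) are trivial for $L=1$, so let $L\ge3$. The *marked edge* joins $(0,0)$ to $(0,1)$. A trajectory on the cylinder is said to *wrap* if some stretch of it is a closed walk with non-zero winding number. The stretch need only return to its starting vertex.

We use one local move repeatedly. Suppose that the two passages at a vertex belong to a closed trajectory $\gamma$ and to another trajectory $S$. Then replacing the tile there by either of the other two tiles *splices* $\gamma$ into $S$. The new trajectory follows $S$ up to that vertex, goes once around $\gamma$ in one direction or the other, and continues along $S$.

**Sublemma 3.1:** The probability that the marked edge lies on a closed trajectory that wraps is at most $\frac{\mu}{1-\mu}W_L$.

**Proof:** Fix $h$. Let $\mathcal E$ be the event that the marked edge lies on a closed wrapping trajectory $\gamma$ that stays strictly between rows $-h$ and $h$. It is enough to bound the probability of $\mathcal E$, and then let $h\to\infty$.

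Let $S=(x_0,\dots,x_J)$ be the sequence of vertices of the wanderer, from its first visit to row $-h$ to its last visit to row $h$. Erase the loops of $S$ as follows. Put $i_0:=0$. Let $j_m$ be the time of the last visit to the vertex $\lambda_m:=x_{i_m}$, and put $i_{m+1}:=j_m+1$. Stop when $j_m=J$. Then $\lambda_0,\lambda_1,\dots$ is a path from row $-h$ to row $h$. The time intervals $[i_m,j_m]$ are disjoint. Call the stretch of $S$ during $[i_m,j_m]$ the *excursion at $\lambda_m$*.

On $\mathcal E$, the trajectory $\gamma$ meets this path, by $\aleph_6$. Let $m$ be the first index with $\lambda_m$ on $\gamma$. Let $\mathcal E(v,\mathsf T)$ be the part of $\mathcal E$ on which $\lambda_m=v$ and the tile at $v$ is $\mathsf T$. Let $\mathcal E'(v,\mathsf T)$ be the set of configurations obtained from $\mathcal E(v,\mathsf T)$ by changing the tile at $v$ to one of the other two. By independence,
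$$\mathbb P\big(\mathcal E(v,\mathsf T)\big)=\frac{p_{\mathsf T}}{1-p_{\mathsf T}}\,\mathbb P\big(\mathcal E'(v,\mathsf T)\big)\le\frac{\mu}{1-\mu}\,\mathbb P\big(\mathcal E'(v,\mathsf T)\big).$$
The change splices $\gamma$ into the wanderer. So on $\mathcal E'(v,\mathsf T)$ the marked edge lies on the wanderer. It remains to prove the following.

**Subsublemma 3.1.1:** The events $\mathcal E'(v,\mathsf T)$ are pairwise disjoint.

**Proof:** We recover $(v,\mathsf T)$ from the new configuration. Since $\gamma$ uses one passage at $v$, the walk $S$ visits $v$ only once, at time $i_m$. Since $\gamma$ avoids rows $\pm h$, the new walk $S'$ is $S$ with $\gamma$ inserted at that time.

By the choice of $m$, the trajectory $\gamma$ avoids $\lambda_0,\dots,\lambda_{m-1}$. So the last visits to these vertices are unchanged, and the loop erasure of $S'$ again begins with $\lambda_0,\dots,\lambda_m=v$. The excursion of $S'$ at $v$ is exactly $\gamma$, and it contains the marked edge.

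But $S'$ uses the marked edge only once, so only one excursion contains it. Thus $v$ is the base point of that excursion, and $\mathsf T$ is the tile that joins its first edge to its last edge. ∎

Summing over $v$ and $\mathsf T$ completes the proof of Sublemma 3.1. ∎

**Sublemma 3.2:** Let $Q(r)$ be the probability that the marked edge lies on a closed trajectory of the cylinder with more than $r$ distinct vertices. Then
$$\theta(r)\le \frac{W_L}{1-\mu}+Q(r).$$

**Proof:** Follow the ray from the marked edge in the plane and on the cylinder, revealing each tile when it is first needed. Use the same tiles in both, until the planar ray first arrives at a vertex that differs from an earlier one by a non-zero multiple of $(L,0)$. Up to that moment, the ray on the cylinder is the projection of the planar ray, and the projection is injective on the vertices visited.

If that moment comes, the trajectory on the cylinder wraps. If it never comes, and the planar ray leaves $[-r,r]^2$, then the trajectory on the cylinder has more than $r$ distinct vertices. So if the planar ray leaves the box, the trajectory on the cylinder is the wanderer, or is closed and wraps, or is closed and has more than $r$ distinct vertices. Apply Sublemma 3.1. ∎

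For fixed $L$, we have $Q(r)\to0$ as $r\to\infty$. This proves Lemma 3(b).

Part (c) needs a polynomial bound on $Q(r)$. For even cylinders, a polynomial bound on the length of trajectories was proved by Li [L]. We give a direct proof of the version that we need.

**Sublemma 3.3:** If $p_{\mathsf A}=p_{\mathsf B}$, then a slab of $h$ rows has more than one through strand with probability at most $CL^{14}/h$.

**Proof:** A *block* is a slab of $2L+1$ rows.

**Subsublemma 3.3.1:** With probability at least $cL^{-8}$, a block contains a closed trajectory with winding number $\pm1$.

**Proof:** Write $L=2n+1$. The wanderer uses at least one vertical edge between any two adjacent rows, so $W_{2n+3}\ge1/(2n+3)$. By Lemma 3(a), the planar ray leaves $[-n-1,n+1]^2$ with at least this probability.

Stop the ray when the range of one of its two coordinates first has length $n+1$. At that time it is still inside this box. The model is invariant under the symmetries of the square. So, with probability at least $c/L$, the box contains a piece of trajectory that crosses $n$ consecutive columns from west to east and stays inside them. There are at most $CL^3$ choices for its first column, its entry row and its exit row.

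By translation invariance, there is a $y$ such that the following event has probability at least $cL^{-4}$. The ray that enters $(1,0)$ from the west stays in columns $1,\dots,n$ and rows $-L,\dots,L$, until it leaves $(n,y)$ eastwards.

The mirror image of this event, in columns $n+1,\dots,2n$, is independent of it and equally likely. If both occur and the vertex $(0,0)$ is empty, the two pieces form the required trajectory. ∎

**Subsublemma 3.3.2:** Fix a slab configuration with at least two through strands, and put a random block on top of it. The number of through strands does not increase, and it decreases with probability at least $cL^{-12}$.

**Proof:** Distinct through strands of the taller slab contain distinct through strands of the original one, so the number does not increase.

Suppose that it does not decrease, and that the block contains a trajectory $\gamma$ as in Subsublemma 3.3.1. By $\aleph_6$, two through strands $S_1,S_2$ meet $\gamma$ at vertices $v_1,v_2$. These are distinct, because a vertex has only two passages. Splice $\gamma$ into $S_1$ at $v_1$. The two through strands now share $v_2$. Change the tile there so as to join their two lower parts. The number of through strands has dropped by two.

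This map changes two tiles of the block. So it is at most $CL^4$-to-one, and it changes probabilities by a bounded factor. If $q$ is the probability of a decrease, Subsublemma 3.3.1 gives $cL^{-8}\le q+CL^4q$. ∎

Stack blocks one at a time. There are at most $L$ through strands to begin with, so the expected number of blocks needed to leave only one is at most $CL^{13}$. Markov's inequality completes the proof of Sublemma 3.3. ∎

To prove Lemma 3(c), we may assume that $r\ge L^{15}$. Put $h:=\lfloor r/(2L)\rfloor-2$. A closed trajectory through the marked edge with more than $r$ distinct vertices occupies more than $r/L$ rows. So it reaches row $h+1$ or row $-h-1$. It therefore crosses one of the slabs $[1,h]$ and $[-h,-1]$ twice. By Sublemma 3.3, $Q(r)\le CL^{15}/r$. With Sublemma 3.2, this completes the proof of Lemma 3. ∎

## Act V. THE LIGHT RETURNS

**Proof of the Mirror Theorem:** Since $\sum_{j\le n}1/(2j+1)\le C\log n$, the lower bound of Lemma 2 gives
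$$\min_{L\le2n+1,\ L\text{ odd}}W_L\ \le\ \frac{C}{\log n}. \tag{Small}$$
By Lemma 3(b), $\theta(\infty)=0$. So almost surely every trajectory that contains a vertical edge is closed. A trajectory with no vertical edge would be an entire row of empty vertices, and almost surely there is none. This proves the first assertion.

Now take $u=1/2$, and let $r$ be large. Use (Small) with $n=\lfloor r^{1/30}\rfloor$, and insert the resulting $L$ in Lemma 3(c). This gives
$$\theta(r)\le \frac{C}{\log r}+\frac{C}{\sqrt r}.$$

For the lower bound, Lemma 3(a) gives $W_{2j+1}\le\theta(r)$ for all $j\ge r$. So by the upper bound of Lemma 2,
$$C(\log r)^2\ \ge\ \sum_{j=r}^{r^2}\frac1{(2j+1)W_{2j+1}}\ \ge\ \frac1{\theta(r)}\sum_{j=r}^{r^2}\frac1{2j+1}\ \ge\ \frac{c\log r}{\theta(r)}.$$
Bounded $r$ are absorbed into the constants. ∎ ∎

## EXODION

### The Skeleton of the Proof

- **Lemma 1** (the exact formula)
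  - 1.1, 1.2: half a cylinder (the only place where $\aleph_2$ is used is 1.1)
  - 1.3, 1.4, 1.5: the same recurrences, and uniqueness
- **Lemma 2** (the logarithm)
  - 2.1, 2.2: the two bounds
- **Lemma 3** (the plane)
  - 3.1, 3.1.1: splicing
  - 3.2: unrolling the cylinder
  - 3.3, 3.3.1, 3.3.2: closed rays are not too long (needed only for the upper bound $C/\log r$)

### A Check by Hand

Take $L=5$, with equal parameters. List the four paired points cyclically as $1,2,3,4$, starting after the unpaired one. The patterns $\{12,34\}$, $\{14,23\}$ and $\{13,24\}$ have probabilities $7/55$, $3/55$ and $1/55$. So a given link between neighbors has probability $17/55$, and a given link between non-neighbors has probability $5/55$.

An edge misses the wanderer in one of two ways. It may lie on a link common to the upper and lower patterns. Or the two patterns may be different and have the same unpaired point, in which case the other four edges form one loop. Counting both ways,
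$$1-W_5=\frac{2(17^2+5^2)+4\,(11^2-7^2-3^2-1^2)}{55^2}=\frac{876}{3025}.$$
Hence $W_5=2149/3025=7\cdot307/55^2$, in agreement with Corollary 1'.
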